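\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}
\newcommand{\RR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}

\title[Positive entropy and ergodicity of symplectomorphisms]
{Positive entropy and ergodicity of generic symplectomorphisms: a short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

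\begin{document}

\begin{abstract}
We give a short proof of the theorem of Avila, Crovisier and Wilkinson that a
$C^1$-generic symplectomorphism with positive volume entropy is partially
hyperbolic and ergodic. Starting, as they do, from a theorem of Bochi, we obtain
both conclusions at once from one oscillating perturbation and a Fourier estimate
for invariant functions. The argument needs no invariant manifolds, accessibility,
Hopf argument or connecting lemma.

In an independent last section, the same perturbation gives a short proof of their
accessibility theorem for partially hyperbolic sets.
\end{abstract}

\maketitle

\section*{Introduction}

Let $M$ be a closed connected manifold of dimension $d\geq 2$, with a volume form
$m$ of total mass one. A diffeomorphism preserving $m$ is \emph{ergodic} when each
of its measurable invariant sets has volume $0$ or $1$. For $C^1$-generic systems,
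a small amount of hyperbolicity forces ergodicity. The first result of this kind
was stated by Ma\~n\'e \cite{M} and proved by Bochi \cite{B1}: a $C^1$-generic
area-preserving surface diffeomorphism is Anosov and ergodic, unless its Lyapunov
exponents vanish almost everywhere. Avila, Crovisier and Wilkinson found the
higher-dimensional versions, first for volume-preserving maps \cite{ACW1} and then
for symplectic ones \cite{ACW2}.

\subsection*{Ergodicity of symplectomorphisms}
Our purpose is a simpler proof of the symplectic theorem. When $M$ carries a
symplectic form $\omega$, the volume $m$ is the normalized top power of $\omega$.
We write $\Diff^r_m(M)$ and $\Symp^r(M,\omega)$ for the spaces of $C^r$
diffeomorphisms preserving $m$ and $\omega$, with the $C^r$ topology.

\begin{thmA}[\cite{ACW2}]
For a generic $f\in\Symp^1(M,\omega)$, either all Lyapunov exponents vanish almost
everywhere, or $f$ is partially hyperbolic and ergodic. In particular, the second
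alternative holds whenever the entropy $h_m(f)$ is positive.
\end{thmA}

Here a compact invariant set $\Lambda$ is called \emph{partially hyperbolic} if it
has a continuous invariant splitting $T_\Lambda M=E^u\oplus E^c\oplus E^s$, with
$E^u$ and $E^s$ nonzero, such that for some $N\geq1$
\[
\|Df^Nv^u\|\geq 2\max(1,\|Df^Nv^c\|),\qquad
\|Df^Nv^s\|\leq \tfrac12\min(1,\|Df^Nv^c\|)
\]
whenever $v^u,v^c,v^s$ are unit vectors of the three bundles at a common point.
(If $E^c=0$, omit the terms with $v^c$.) When $\Lambda=M$, the map $f$ itself is
called partially hyperbolic. We share our starting point with \cite{ACW2}.

\begin{theorem}[Bochi {\cite[\S1]{B2}}]\label{t.bochi}
For a generic $f\in\Symp^1(M,\omega)$, the set of points with a nonzero Lyapunov
exponent is covered, up to a null set, by countably many partially hyperbolic sets.
\end{theorem}

This theorem leaves open whether a partially hyperbolic set of positive volume is
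all of $M$, and whether the map is ergodic. In \cite{ACW2} the set is first seen to
be a union of stable and unstable leaves, using \cite{AB,Zh}. An extension of the
accessibility theorem of Dolgopyat and Wilkinson \cite{DW}, which takes up most of
that paper, gives it an interior point. Generic transitivity \cite{ABC}, a
consequence of the connecting lemma for pseudo-orbits, shows that it equals $M$.
Ergodicity then comes from the theory of nonuniform center bunching of Avila, Bochi
and Wilkinson \cite{ABW}.

\subsection*{Partial hyperbolicity and invariant functions}
We replace these four steps by a direct proof of the next statement.

\begin{thmB}
Let $\cD$ be $\Symp^r(M,\omega)$ or $\Diff^r_m(M)$, with $r=1$ or $r=\infty$. A
generic $f\in\cD$ has the following property: if $\Lambda$ is a partially
hyperbolic set for $f$ and $m(\Lambda)>0$, then $\Lambda=M$ and $f$ is ergodic.
\end{thmB}

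\begin{proof}[Proof of Theorem A]
Let $f$ satisfy the conclusions of Theorems~\ref{t.bochi} and~B. If some exponent
is nonzero on a set of positive volume, then $f$ has a partially hyperbolic set of
positive volume, and Theorem~B applies. Otherwise $h_m(f)=0$, since by Ruelle's
inequality \cite{Ru} the entropy is at most the integral of the sum of the positive
exponents.
\end{proof}

The idea of Theorem~B is the following. In a small ball, compose $f$ with a shear
\[
h(x)=x+\eps\cos(\tau\ell(x))\,v,
\]
where $\ell$ is a linear form with $\ell(v)=0$, the frequency $\tau$ is large, and
$\eps$ is a large negative power of $\tau$. Let $\phi\in L^2$ be invariant under
$h\circ f$. The local Fourier coefficients of $\phi$ and $\phi\circ h$ at the
frequency $\tau\ell$ differ by about $\eps/2$ times a local average of
$\partial_v\phi$. But the dynamics sends this frequency to infinity, both in the
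future and in the past, and an invariant $L^2$ function has almost no mass at
escaping frequencies. So both coefficients are $o(\eps)$, and $\partial_v\phi$ is
weakly small. By Baire's theorem it is generically zero.

Besides Plancherel's formula and integration by parts, the proof uses two classical
facts about each of the spaces $\cD$.
\begin{itemize}
\item[(F1)] The $C^\infty$ maps are dense in $\cD$ (Zehnder \cite{Ze} for
$\Symp^1$, Avila \cite{A} for $\Diff^1_m$).
\item[(F2)] A generic map in $\cD$ has only countably many periodic points
(Robinson \cite{Ro}).
\end{itemize}

Cutting Fourier space into cones, chart by chart, is a technique of Baladi and
Tsujii \cite{BT}. The escape of frequencies underlies the microlocal approach to
Anosov systems; see \cite{FRS} for a proof of mixing and \cite{DZ} for a related
regularity argument. What we add is an estimate that stays below the size of the
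perturbation, and its use to control the center direction. The semicontinuity in
Lemma~\ref{l.baire} is standard; compare \cite{AB}.

\subsection*{Accessibility}
Although Theorem~A no longer depends on it, we also reprove the accessibility
theorem \cite[Theorem~B]{ACW2}. A partially hyperbolic set is \emph{bisaturated}
if it contains the strong stable and strong unstable manifolds of its points. Two
of its points lie in the same \emph{accessibility class} if a finite chain of arcs
in such manifolds joins them. The set is \emph{accessible} if it is a single class.

\begin{thmC}[\cite{ACW2}]
Let $\cD$ be $\Diff^1(M)$, $\Diff^1_m(M)$ or $\Symp^1(M,\omega)$, and let $\Lambda$
be a partially hyperbolic set for $f_0\in\cD$. There are neighborhoods $K$ of
$\Lambda$ and $\cU\subset\cD$ of $f_0$ such that, for $g$ in an open and dense
subset of $\cU$, every nonempty bisaturated set of $g$ contained in $K$ equals $M$
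and is accessible.
\end{thmC}

Here the splitting for $g$ is the continuation of the one on $\Lambda$. The case
$\Lambda=M$ is the theorem of \cite{DW}. From \cite{DW,ACW2} we keep the use of
Brin's quadrilaterals \cite{Br}, of supports with a long return time, and of
Brouwer's theorem. The semicontinuity of bisaturated sets appears in \cite{RRU}.
The gain is that our return time does not depend on the size of the perturbation.
One can therefore perturb in one ball at a time, and the families of center disks
and the covering lemmas of \cite{DW,ACW2} are not needed.

\subsection*{Discussion of recent work}
Tang and Li \cite{TL} prove that ergodicity is generic in $\Diff^1_m(M)$. This
gives no information on symplectomorphisms when $d>2$, since they form a nowhere
dense subset. According to \cite[\S1.1]{RH}, announcements by Feng and Zhu and by
Burns, F.~Rodriguez Hertz, J.~Rodriguez Hertz, Ures and Wilkinson together yield
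the Pugh--Shub stable ergodicity conjecture in higher regularity, by way of
accessibility. For smooth volume-preserving maps and $\Lambda=M$ this is stronger
than Theorem~B, which says nothing about stable ergodicity. We use none of these
results.

\section{Notation and outline of the proof of Theorem B}

Until Section~\ref{s.access}, $\cD$ is one of the spaces of Theorem~B. We fix a
Riemannian metric on $M$. Smooth means $C^\infty$, and $\langle\cdot,\cdot\rangle$
is the Hermitian product of $L^2=L^2(M,m)$.

\subsection{Invariant functions}
For $g\in\Diff^1_m(M)$ and a compact set $K\subset M$, let $I(g,K)$ be the set of
$\phi\in L^2$ of norm at most $1$ that satisfy $\phi\circ g=\phi$ and vanish
outside $K$. Define a seminorm on $L^2$ by
\[
\|u\|_{g,K}=\sup_{\phi\in I(g,K)}|\langle u,\phi\rangle|.
\]
It is bounded by the $L^2$ norm and increases with $K$. It does not change if $u$
is replaced by $u\circ g$, or $g$ by $g^{-1}$. Fix a countable family $\cK$ of
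compact sets that contains arbitrarily small neighborhoods of every compact subset
of $M$.

\begin{lemma}\label{l.baire}
A generic $f\in\cD$ is a point of continuity of $g\mapsto\|u\|_{g,K}$ for all
$u\in L^2$ and $K\in\cK$.
\end{lemma}

\begin{proof}
Let $g_n\to g$, and let $\phi$ be a weak limit of functions $\phi_n\in I(g_n,K)$.
For continuous $w$ we have $w\circ g_n\to w\circ g$ uniformly, so
$\langle w\circ g-w,\phi\rangle=0$. Hence $\phi\in I(g,K)$. By weak compactness of
the unit ball, $g\mapsto\|u\|_{g,K}$ is upper semicontinuous, and its points of
continuity form a residual set. As $\|u\|_{g,K}$ is $1$-Lipschitz in $u$, it is
enough to intersect these sets over $K\in\cK$ and a countable dense set of $u$.
\end{proof}

\subsection{Waves}
A \emph{wave} with \emph{phase} $S\in C^\infty(M,\RR)$ is a family of smooth
divergence-free vector fields of the form
\[
X_\tau=\operatorname{Re}\big(e^{i\tau S}Y_\tau\big),\qquad \tau\geq1,
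\]
where the complex vector fields $Y_\tau$ are bounded in each $C^n$ norm. Its
pullback by a smooth volume-preserving diffeomorphism $f$ is a wave with phase
$S\circ f$. Given an integer $q\geq 2d+6$, we put
\[
\eps=\tau^{-q},\qquad h_\tau=\text{the time-$\eps$ map of }X_\tau .
\]
As $\tau\to\infty$ we have, in charts,
\begin{equation}\label{e.h}
h_\tau\to\mathrm{id}\ \text{ in } C^{q-1},\qquad
D^nh_\tau=O(\tau^{n-1})\ \text{ for every } n\geq1 .
\end{equation}
Indeed $\|\eps X_\tau\|_{C^n}=O(\tau^{n-q})$, which gives the first assertion. It
also shows that in coordinates dilated by $\tau$ the field $\eps X_\tau$, and
hence its time-one map, has bounded derivatives of every order. This is the second
assertion.

\subsection{Two propositions}
The first proposition says that invariant functions are almost orthogonal to
oscillations with escaping frequency. It is important that $K$ and $\cE$ do not
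depend on the smooth map $f$ or on the wave.

\begin{proposition}[Escaping frequencies]\label{p.escape}
Let $\Lambda$ be a partially hyperbolic set for $f_0\in\Diff^1_m(M)$. There are a
compact neighborhood $K$ of $\Lambda$, an open neighborhood $\cU$ of $f_0$ in
$\Diff^1_m(M)$ and an open set $\cE\subset T^*M$, with $2\cE\subset\cE$, that have
the following properties.
\begin{enumerate}
\item If $p\in\Lambda$ and $\xi\in T_p^*M$ does not vanish on $E^u_p$, then the
covector $\xi\circ Df_0^n$ at $f_0^{-n}(p)$ belongs to $\cE$ for all large $n$.
\item Let $f\in\cU$ be smooth, let $X_\tau$ be a wave whose phase satisfies
$\|dS\|\leq1$, let $q\geq 2d+6$, and set $g=h_\tau\circ f$. If $a,\Theta$ are
smooth functions, $\Theta$ is real and $d\Theta\in\cE$ on $\supp a$, then
\[
\|a\,e^{i\tau\Theta}\|_{g,K}=o(\eps)\qquad\text{as }\tau\to\infty .
\]
\end{enumerate}
\end{proposition}

The second is deduced from the first by means of the shear.

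\begin{proposition}[Removing derivatives]\label{p.local}
Let $\Lambda$ be a partially hyperbolic set for $f_0\in\cD$ and let $p\in\Lambda$
be nonperiodic. There are a set $K\in\cK$ containing $\Lambda$, a coordinate ball
$B$ around $p$ in which $m$ has constant density, and a basis $v_1,\dots,v_d$ of
$\RR^d$ such that
\[
\liminf_{g\to f_0,\ g\in\cD}\ \|\partial_{v_j}\chi\|_{g,K}=0
\qquad\text{for all }\chi\in C_c^\infty(B)\text{ and }1\leq j\leq d .
\]
\end{proposition}

\subsection{Proof of Theorem B from Proposition~\ref{p.local}}
Let $f$ satisfy (F2) and the conclusion of Lemma~\ref{l.baire}. Let $\Lambda$ be a
partially hyperbolic set for $f$, and let $\phi$ be the indicator function of a
measurable invariant subset of $\Lambda$.

At a nonperiodic point $p\in\Lambda$, Proposition~\ref{p.local} and continuity give
$\|\partial_{v_j}\chi\|_{f,K}=0$ for all $\chi$ and $j$. Since $\phi\in I(f,K)$,
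the distributional derivatives of $\phi$ vanish on $B$. So $\phi$ is almost
everywhere constant near $p$. The same is clear near points outside $\Lambda$.

Consider the set of points near which $\phi=0$ almost everywhere, and the set of
points near which $\phi=1$ almost everywhere. They are open and disjoint, and their
union has countable complement. This union is connected because $d\geq2$, so one of
the two sets is empty. Thus every invariant subset of $\Lambda$ has volume $0$ or
$1$. If $m(\Lambda)>0$, the closed set $\Lambda$ has full volume. Hence
$\Lambda=M$, and $f$ is ergodic. \qed

\section{Proof of Proposition~\ref{p.escape}}

\subsection{Charts and cones}
Write $E^{cs}=E^c\oplus E^s$, and let $(E^{cs})^\perp\subset T^*_\Lambda M$ be its
annihilator. Partial hyperbolicity has the following immediate consequence.
\begin{itemize}
\item[$(*)$] If $\xi\in T^*_\Lambda M$ does not vanish on $E^u$, then as
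$n\to+\infty$ the norm of $\xi\circ Df_0^n$ tends to infinity and its angle with
$(E^{cs})^\perp$ tends to zero, uniformly on compact sets of such $\xi$.
\end{itemize}

Around $z\in\Lambda$ take a chart in which $m$ is Lebesgue measure, and in this
chart the constant closed cone of covectors
\[
\cC=\{\xi\in\RR^d:\ \|\xi|_{E^{cs}_z}\|\leq\|\xi|_{E^u_z}\|\}.
\]
If $Q$ is a small closed ball around $z$ and $x\in Q\cap\Lambda$, then
$(E^{cs}_x)^\perp\setminus\{0\}\subset\Int\cC$, and no nonzero element of $\cC$
vanishes on $E^u_x$. Choose finitely many such pairs $(Q_j,\cC_j)$, $1\leq j\leq L$,
so that the interiors of the $Q_j$ cover $\Lambda$. Points and covectors over $Q_j$
are read in the $j$th chart, with Euclidean norm $|\cdot|$.

By $(*)$ there is $N\geq1$ such that, for $x\in\Lambda\cap Q_k\cap f_0^{-N}(Q_j)$
and $0\neq\xi\in\cC_j$,
\begin{equation}\label{e.N}
\xi\circ D_xf_0^N\in\Int\cC_k\qquad\text{and}\qquad|\xi\circ D_xf_0^N|>2|\xi| .
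\end{equation}
Let $\Xi=\{1,\dots,L\}\times\RR^d$, with Lebesgue measure on each copy of $\RR^d$.
For $R>0$ let
\[
\Omega_R=\{(j,\xi)\in\Xi:\ \xi\in\cC_j,\ |\xi|\geq R\}.
\]
There are $c>0$ and open neighborhoods $U$ of $\Lambda$ and $\cU$ of $f_0$ such that
\begin{equation}\label{e.gap}
|\xi\circ D_xf^N-\eta|\geq c\,(|\xi|+|\eta|)
\end{equation}
whenever $f\in\cU$, $R>0$, $(j,\xi)\in\Omega_R$, $(k,\eta)\notin\Omega_{2R}$ and
$x\in U\cap Q_k\cap f^{-N}(Q_j)$. For otherwise, normalizing $|\xi|+|\eta|=1$ and
passing to a limit, we would find $x\in\Lambda\cap Q_k\cap f_0^{-N}(Q_j)$ and
$0\neq\xi\in\cC_j$ such that $\eta=\xi\circ D_xf_0^N$ satisfies
$\eta\notin\Int\cC_k$ or $|\eta|\leq2|\xi|$. This contradicts \eqref{e.N}.

Shrinking $\cU$, we find $A\geq1$ such that, on every $Q_k$,
\begin{equation}\label{e.A}
|d(S\circ f^n)|\leq cA/2\qquad\text{if } f\in\cU,\ \ 1\leq n\leq N,\ \ \|dS\|\leq1 .
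\end{equation}
Let $\cE$ be the set of $(x,\xi)\in T^*M$ such that $\xi\in\Int\cC_k$ and $|\xi|>A$
in every chart $k$ with $x\in Q_k$. It is open, $2\cE\subset\cE$, and item~(1)
follows from $(*)$. Finally, choose real functions
$\kappa_j\in C_c^\infty(U\cap\Int Q_j)$ such that $\sum\kappa_j^2\leq1$, with
equality on a compact neighborhood $K$ of $\Lambda$.

It remains to prove item~(2). From now on $\tau$ is large. Constants may depend on
$f$, $q$, $a$, $\Theta$ and the wave, but not on $\tau$, $R$ or the frequencies.

\subsection{An oscillatory integral}
We use nonstationary phase in the following form.

\begin{lemma}\label{l.phase}
Let $\sigma\geq s\geq1$. Let $b$ be smooth and supported in a fixed ball of
$\RR^d$, and let $\Psi$ be real and smooth near $\supp b$. Suppose that on
$\supp b$
\[
|d\Psi|^{-1}=O(\sigma^{-1}),\qquad D^nb=O(s^n),\qquad D^{n+1}\Psi=O(\sigma s^n)
\]
for every $n\geq0$. Then $\int b\,e^{i\Psi}=O((s/\sigma)^n)$ for every $n$.
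\end{lemma}

\begin{proof}
Integration by parts replaces $b$ by
$b_1=i\operatorname{div}(b\,\nabla\Psi/|\nabla\Psi|^2)$, and $(\sigma/s)b_1$ obeys
bounds of the same form as $b$. Repeat $n$ times.
\end{proof}

For $\alpha=(j,\xi)\in\Xi$ define
$e_\alpha(x)=(2\pi)^{-d/2}\kappa_j(x)e^{i\xi\cdot x}$, a smooth function on $M$.
For $\alpha,\beta\in\Xi$ put
\[
G(\alpha,\beta)=\langle e_\alpha\circ g^N,e_\beta\rangle .
\]

\begin{lemma}\label{l.kernel}
Let $R\geq A\tau$, $\alpha=(j,\xi)\in\Omega_R$ and
$\beta=(k,\eta)\notin\Omega_{2R}$. Then, with $\sigma=|\xi|+|\eta|$,
\[
G(\alpha,\beta)=O(\eps\,\sigma^{-d-1}).
\]
\end{lemma}

\begin{proof}
We have $\sigma\geq A\tau\geq\tau$, so $\eps\geq\sigma^{-q}$. Terms that are
$O(\sigma^{-n})$ for every $n$ are therefore negligible.

\emph{Suppose that $\sigma\geq\tau^2$.} Up to a constant factor, $G$ is an integral
with amplitude $\kappa_k\cdot(\kappa_j\circ g^N)$ and phase
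$\xi\cdot g^N(x)-\eta\cdot x$. By \eqref{e.h} we have $g\in\cU$ and
$D^n(g^N)=O(\tau^{n-1})$ for $n\geq1$. So \eqref{e.gap} holds for $g$, and
Lemma~\ref{l.phase} applies with $s=\tau$. It gives
$G=O((\tau/\sigma)^n)=O(\sigma^{-n/2})$ for every $n$.

\emph{Suppose that $\sigma\leq\tau^2$.} Here we expand in $\eps$. Write
\[
g^N=f^N\circ H_N\circ\dots\circ H_1,\qquad H_n=f^{-n}\circ h_\tau\circ f^n .
\]
The map $H_n$ is the time-$\eps$ map of $W_n=(f^n)^*X_\tau$, a wave with phase
$S\circ f^n$. Let $w=e_\alpha\circ f^N$. Since $\tau\leq\sigma$, all the second
derivatives $W_nW_{n'}w$ are $O(\sigma^2)$. Taylor's formula along each of the $N$
flows gives, uniformly on $M$,
\[
e_\alpha\circ g^N=w+\eps\sum_{n=1}^NW_nw+O(\eps^2\sigma^2).
\]
The remainder has the required size, because
$\eps\sigma^{d+3}\leq\tau^{2d+6-q}\leq1$.

Each of $\langle w,e_\beta\rangle$ and $\sigma^{-1}\langle W_nw,e_\beta\rangle$ is
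a sum of at most two oscillatory integrals. Their amplitudes have bounded
derivatives of every order and are supported in $U\cap Q_k\cap f^{-N}(Q_j)$. Their
phases are
\[
\Psi(x)=\xi\cdot f^N(x)-\eta\cdot x+\theta\,\tau S(f^n(x)),\qquad\theta\in\{-1,0,1\}.
\]
By \eqref{e.gap} and \eqref{e.A}, $|d\Psi|\geq c\sigma-cA\tau/2\geq c\sigma/2$.
Lemma~\ref{l.phase} with $s=1$ shows that these terms are negligible.
\end{proof}

\subsection{Conclusion of the proof of Proposition~\ref{p.escape}}
Define $T\colon L^2\to L^2(\Xi)$ by $Tu(\alpha)=\langle u,e_\alpha\rangle$. By
Plancherel's formula, $T^*T$ is multiplication by $\sum\kappa_j^2$. In particular
$\|T\|\leq1$. Since $g$ preserves $m$, the operator
\[
\cL F=T\big((T^*F)\circ g^{-N}\big),\qquad\text{that is,}\qquad
\cL F(\alpha)=\int_\Xi\overline{G(\alpha,\beta)}\,F(\beta)\,d\beta,
\]
has norm at most $1$ on $L^2(\Xi)$.

Let $\phi\in I(g,K)$ and $F=T\phi$. Then $T^*F=\phi$, and hence $\cL F=F$. Split
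$F$ into its parts inside and outside $\Omega_{2R}$. Using $\|\cL\|\leq1$ for the
first part and the Cauchy--Schwarz inequality for the second, we get
\[
\|F\|_{L^2(\Omega_R)}\leq\|F\|_{L^2(\Omega_{2R})}
+\|G\|_{L^2(\Omega_R\times(\Xi\setminus\Omega_{2R}))}.
\]
For $R\geq A\tau$, Lemma~\ref{l.kernel} bounds the last term by a constant times
\[
\eps\Big(\int_R^\infty\sigma^{-2d-2}\,\sigma^{2d-1}\,d\sigma\Big)^{1/2}\leq\eps/R .
\]
Add these inequalities for $R=2^nA\tau$, $n\geq0$. As $F$ is square integrable,
$\|F\|_{L^2(\Omega_R)}\to0$ when $R\to\infty$. Therefore, uniformly in $\phi$,
\begin{equation}\label{e.mass}
\|F\|_{L^2(\Omega_{A\tau})}=O(\eps/\tau).
\end{equation}

Now let $u=ae^{i\tau\Theta}$ and $\beta=(k,\eta)\notin\Omega_{A\tau}$. The values
of $d\Theta$ on $Q_k\cap\supp a$ form a compact subset of the open set
$\{\xi\in\Int\cC_k:|\xi|>A\}$, and $\eta/\tau$ lies outside this open set. So
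$|\tau\,d\Theta-\eta|\geq c'(\tau+|\eta|)$ on $Q_k\cap\supp a$, for a constant
$c'>0$. By Lemma~\ref{l.phase}, $Tu(\beta)=O((\tau+|\eta|)^{-n})$ for every $n$.
With \eqref{e.mass} this gives
\[
|\langle u,\phi\rangle|=|\langle Tu,F\rangle|
\leq\|u\|_{L^2}\|F\|_{L^2(\Omega_{A\tau})}
+\|Tu\|_{L^2(\Xi\setminus\Omega_{A\tau})}=O(\eps/\tau),
\]
uniformly in $\phi\in I(g,K)$. \qed

\section{Proof of Proposition~\ref{p.local}}

Apply Proposition~\ref{p.escape} to $f_0$ and to $f_0^{-1}$. Call the two sets of
covectors $\cE^+$ and $\cE^-$, and take $K\in\cK$ containing $\Lambda$ and contained
in both of the resulting neighborhoods of $\Lambda$.

\subsection{Choice of the direction}\label{ss.direction}
Take a chart centered at $p$ in which $\omega$, or $m$ in the volume-preserving
case, is constant. We need a vector $v$, a linear form $\ell$ and a skew-symmetric
matrix $\Pi$ such that
\begin{itemize}
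\item[--] the vector fields $\Pi\nabla H$, for smooth $H$, preserve $\omega$
(respectively $m$);
\item[--] $v=\Pi\nabla\ell$, so that $\ell(v)=0$;
\item[--] $\ell$ vanishes neither on $E^u_p$ nor on $E^s_p$.
\end{itemize}
Every $v$ outside two proper subspaces occurs in such a triple. In the symplectic
case, take for $\Pi$ the invertible matrix that defines Hamiltonian vector fields.
In the volume-preserving case every skew-symmetric $\Pi$ is allowed. Given
$v\notin E^u_p\cup E^s_p$, choose $\ell$ with $\ell(v)=0$ satisfying the third
condition, and then $\Pi$ with $\Pi\nabla\ell=v$.

Fix a basis $v_1,\dots,v_d$ of such vectors. It suffices to find a ball $B$ for one
of them, say $v$, since we can then take the smallest of the $d$ balls.

\subsection{Choice of the support}
Extend $\ell$ from a neighborhood of $p$ to a smooth function $S$ on $M$.
Multiplying $\ell$, $S$ and $v$ by a small constant, we may assume that
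$\|dS\|\leq1$ and $\|d(S\circ f)\|\leq1$ for all $f$ that are $C^1$-close to $f_0$.
By Proposition~\ref{p.escape}(1) there is $J\geq1$ such that, for both signs,
$d(S\circ f_0^{\pm J})$ belongs to $\cE^\pm$ at the point $f_0^{\mp J}(p)$. Recall
that $p$ is not periodic. So there is a closed ball $V$ centered at $p$, on which
$S=\ell$, such that for all $f$ that are $C^1$-close to $f_0$,
\begin{gather}
f^n(V)\cap V=\emptyset\quad\text{for }0<|n|\leq J,\label{e.return}\\
d(S\circ f^{\pm J})\in\cE^\pm\quad\text{on }f^{\mp J}(V).\label{e.inE}
\end{gather}
Let $B$ be the concentric open ball of half the radius. Let
$\psi\in C_c^\infty(\Int V)$ take values in $[0,1]$ and equal $1$ near
$\overline B$.

\subsection{The perturbation}
The vector fields
\begin{equation}\label{e.X}
X_\tau=\Pi\nabla\big(\tau^{-1}\psi\sin(\tau\ell)\big)
=\operatorname{Re}\big(e^{i\tau S}(\psi v-i\tau^{-1}\Pi\nabla\psi)\big)
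\end{equation}
form a wave supported in $V$. Let $\cV$ be any open neighborhood of $f_0$ in $\cD$.
By (F1), choose a smooth $f\in\cV$ so close to $f_0$ that the preceding properties
hold and Proposition~\ref{p.escape}(2) applies to $f$ and $f^{-1}$. Set $h=h_\tau$
and $g=h\circ f$. By \eqref{e.h} we can fix $q\geq 2d+6$ so that $g\in\cV$ for all
large $\tau$. We will show that $\|\partial_v\chi\|_{g,K}\to0$ as $\tau\to\infty$,
for every $\chi\in C^\infty_c(B)$.

Observe that $g^{-1}=(f^{-1}\circ h^{-1}\circ f)\circ f^{-1}$, and that the map in
parentheses is the time-$\eps$ map of the wave $-f^*X_\tau$, with phase $S\circ f$.
Thus the conclusion of Proposition~\ref{p.escape}(2) holds for $\cE^-$ as well as
for $\cE^+$.

By \eqref{e.return}, we have $g^J=f^J$ and $g^{-J}\circ h=f^{-J}$ on $V$. A
function $u$ supported in $V$ therefore satisfies $u\circ g^{-J}=u\circ f^{-J}$ and
$u\circ h^{-1}\circ g^J=u\circ f^J$. Hence
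\[
\|u\|_{g,K}=\|u\circ f^{-J}\|_{g,K},\qquad
\|u\circ h^{-1}\|_{g,K}=\|u\circ f^{J}\|_{g,K}.
\]
Take $\zeta_1=\chi\,e^{i\tau\ell}$ and $\zeta_2=(\partial_v\chi)\,e^{2i\tau\ell}$.
These identities, \eqref{e.inE} and Proposition~\ref{p.escape}(2) give
\begin{equation}\label{e.three}
\|\zeta_1\|_{g,K}+\|\zeta_1\circ h^{-1}\|_{g,K}+\|\zeta_2\|_{g,K}=o(\eps).
\end{equation}
On the other hand, $\ell(v)=0$ implies that
$h^{-1}(x)=x-\eps\cos(\tau\ell(x))v$ and $\ell\circ h^{-1}=\ell$ near
$\overline B$. So, uniformly on $M$,
\[
\zeta_1-\zeta_1\circ h^{-1}
=\eps\cos(\tau\ell)\,e^{i\tau\ell}\,\partial_v\chi+O(\eps^2)
=\frac\eps2\,(\partial_v\chi+\zeta_2)+O(\eps^2).
\]
Dividing by $\eps$ and using \eqref{e.three}, we obtain
$\|\partial_v\chi\|_{g,K}\to0$. \qed

\medskip
This completes the proofs of Theorems~A and~B.

\section{Proof of Theorem C}\label{s.access}

Now $\cD$ is one of the spaces of Theorem~C. From the preceding sections we use
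only \S\ref{ss.direction} and the vector field \eqref{e.X}. When $\cD=\Diff^1(M)$,
we define them as in the volume-preserving case, in an arbitrary chart.

By the stable manifold theorem \cite{HPS}, there are a compact neighborhood $K$ of
$\Lambda$ and an open neighborhood $\cU$ of $f_0$ with the following properties.
For $g\in\cU$ the set $\Lambda_g=\bigcap_{n\in\mathbb Z}g^n(K)$ is partially
hyperbolic. Its bundles $E^u_g,E^c_g,E^s_g$, and its local strong manifolds viewed
as $C^1$ disks, depend continuously on $g\in\cU$ and $x\in\Lambda_g$. It follows
that Hausdorff limits of bisaturated sets in $K$ are bisaturated. Hence $\Lambda_g$
has a largest bisaturated subset $\Gamma_g$, possibly empty, and the condition
$\Gamma_g=\emptyset$ is open.

\subsection{Flows along the leaves}\label{ss.flows}
Fix $f_1\in\cU$ and $p\in\Lambda_{f_1}$. Take a chart and a basis $v_1,\dots,v_d$
as in \S\ref{ss.direction}, with $v_j\notin E^u_p\cup E^s_p$. From now on $|\cdot|$
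is the maximum norm in this basis, and $B_r$ is the closed cube of radius $r$
centered at $p=0$.

Let $v$ be one of the $v_j$, with its form $\ell$. For $*=u,s$, choose
$e^*\in E^*_p$ with $\ell(e^*)=1$, and a complement $P^*$ of $E^*_p$ with
$v\in P^*\subset\ker\ell$. For $(g,x)$ near $(f_1,p)$ with $x\in\Lambda_g$, let
$Z^*_g(x)$ be the unique vector of $E^*_g(x)$ in $e^*+P^*$. For small $t$, let
$\varphi^*_t(x)$ be the unique point of the local $*$-manifold of $x$ in
$x+te^*+P^*$. Then $\varphi^*$ is a continuous local flow on $\Gamma_g$ near $p$.
Its velocity is $Z^*_g$, and $\ell(\varphi^*_t(x))=\ell(x)+t$.

\subsection{Following a straight line}

\begin{lemma}\label{l.line}
If $p$ is not periodic for $f_1$, there are $\rho>0$ and an open neighborhood
$\cV\subset\cU$ of $f_1$ with the following property. For each
$v\in\{v_1,\dots,v_d\}$ and all $g$ in an open and dense subset of $\cV$, there is
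a continuous map
\[
[-3\rho,3\rho]\times(\Gamma_g\cap B_{5\rho})\to\Gamma_g,\qquad(t,x)\mapsto\Phi_t(x),
\]
such that $\Phi_t(x)$ is in the accessibility class of $x$ and
$|\Phi_t(x)-x-tv|\leq\rho/d$.
\end{lemma}

\begin{proof}
Let $\gamma=1/(20d)$, and let $J$ be a large integer, specified below. Choose
$\rho$ and $\cV$ so small that \eqref{e.return} holds for $V=B_{11\rho}$ and all
$f\in\cV$. Define $X_\tau$ by \eqref{e.X}, with $\psi$ supported in $V$ and equal
to $1$ near $B_{10\rho}$.

Fix $f\in\cV$ and a small $\delta>0$. Let $h$ be the time-$\delta/\tau$ map of
$X_\tau$, and let $g=h\circ f$. The letter $C$ will denote constants independent of
$J,\rho,f,\delta,\tau$. As $\tau\to\infty$, the map $h$ tends uniformly to the
identity, and eventually $\|Dh-I\|\leq C\delta$. So $g$ is as $C^1$-close to $f$ as
we wish, and it suffices to construct $\Phi$ for all maps in a neighborhood of $g$.

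\emph{Step 1: the new bundles.} Extend $Z^u_f$ and $Z^s_f$ continuously from
$\Lambda_f\cap V$ to $V$. We claim that for large $\tau$, on
$\Lambda_g\cap B_{10\rho}$,
\begin{equation}\label{e.bundles}
|Z^u_g+\delta\sin(\tau\ell)\,v-Z^u_f|<\gamma\delta,\qquad
|Z^s_g-Z^s_f|<\gamma\delta .
\end{equation}
Take any sequence $\tau\to\infty$ and points $y_\tau\in\Lambda_g\cap B_{10\rho}$.
Along a subsequence, $y_\tau$ tends to some $y\in\Lambda_f$. We may also assume,
for each $n\geq0$, that $E^u_g(g^{-n}y_\tau)$ tends to a subspace $F_n$ of
$T_{f^{-n}y}M$, and that $Dh(h^{-1}g^{-n}y_\tau)$ tends to an automorphism $L_n$ of
this tangent space. Then
\[
F_n=L_n\,Df\,F_{n+1},\qquad\|L_n-I\|\leq C\delta,\qquad
L_n=I\ \text{ for }1\leq n\leq J .
\]
For small $\delta$, continuity of the bundles shows that each $F_n$ is the graph of
a linear map $E^u_f\to E^c_f\oplus E^s_f$ of norm $a_n\leq1$. There is $N$,
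depending only on $f_1$, such that $Df^N$ at least halves the slopes of such
graphs. Thus
\[
a_n\leq\tfrac12a_{n+N}+C\max_{n\leq k<n+N}\|L_k-I\| .
\]
This gives first $\sup a_n\leq C\delta$, and then $a_1\leq C2^{-J/N}\delta$. So
$L_0^{-1}F_0=Df\,F_1$ is within $C2^{-J/N}\delta$ of $E^u_f(y)$.

On $B_{10\rho}$ we have $h^{-1}(x)=x-\delta\tau^{-1}\cos(\tau\ell(x))v$, and so
\[
Dh^{-1}Z^u_g=Z^u_g+\delta\sin(\tau\ell)\,v\ \in\ e^u+P^u .
\]
Evaluated at $y_\tau$, this vector tends to the vector of $L_0^{-1}F_0$ in
$e^u+P^u$, which is within $C2^{-J/N}\delta$ of $Z^u_f(y)$. We take $J$ such that
$C2^{-J/N}<\gamma$, and the first inequality of \eqref{e.bundles} follows. The
second is proved in the same way along the forward orbit of $y$. There the
recursion reads $F_n=Df^{-1}L_{n+1}^{-1}F_{n+1}$, so $L_0$ does not appear.

For fixed $\tau$, the strict inequalities \eqref{e.bundles} persist when $g$ is
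replaced by any nearby map in $\cD$. They are all that the next step uses.

\emph{Step 2: loops.} Starting from a point of $\Gamma_g$, increase $\ell$ by
$2\pi/\tau$, following $\varphi^u$ where $\sin(\tau\ell)<0$ and $\varphi^s$
elsewhere. Then decrease $\ell$ by $2\pi/\tau$, following $\varphi^u$ backward
where $\sin(\tau\ell)>0$ and $\varphi^s$ backward elsewhere. Call this a positive
loop. It takes time $4\pi/\tau$. It depends continuously on the starting point,
since legs appear and disappear with length zero.

Each flow is followed for a time $\pi/\tau$ in each direction, and for large $\tau$
the fields $Z^u_f,Z^s_f$ vary by less than $\gamma\delta$ along the loop. By
\eqref{e.bundles}, a positive loop inside $B_{10\rho}$ therefore moves its starting
point by
\[
\delta\Big(\int_0^{2\pi/\tau}|\sin\tau t|\,dt\Big)v=\frac{4\delta}{\tau}\,v,
\]
with an error at most $2\gamma\delta\cdot4\pi/\tau$. Exchanging $\varphi^u$ and
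$\varphi^s$ gives a negative loop, which moves it by $-4\delta v/\tau$ with the same
error bound.

Let $\Phi_t(x)$ be the point reached from $x$ at time $\pi|t|/\delta$ by repeating
loops of the sign of $t$. It is continuous in $(t,x)$, and for large $\tau$
\[
|\Phi_t(x)-x-tv|\leq2\pi\gamma|t|+O(1/\tau)\leq\rho/d .
\]
This estimate also keeps the path inside $B_{9\rho}$, so $\Phi_t(x)$ is defined for
all $|t|\leq3\rho$ and $x\in\Gamma_g\cap B_{5\rho}$.
\end{proof}

\subsection{Conclusion of the proof of Theorem C}
Let $\cO\subset\cV$ be the intersection of the $d$ open and dense sets of
Lemma~\ref{l.line}. For $g\in\cO$, let $\Phi^1,\dots,\Phi^d$ be the corresponding
maps. Given $x\in\Gamma_g\cap B_\rho$ and $t=\sum t_jv_j\in B_{3\rho}$, the point
\[
P(t)=\Phi^d_{t_d}\circ\dots\circ\Phi^1_{t_1}(x)
\]
is well defined and satisfies $|P(t)-x-t|\leq\rho$. For any $y\in B_\rho$, the
continuous map $t\mapsto t+y-P(t)$ sends $B_{3\rho}$ into itself. By Brouwer's
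theorem $y=P(t)$ for some $t$. Thus, \emph{for $g\in\cO$, the cube $B_\rho$ is
either disjoint from $\Gamma_g$ or contained in one accessibility class.}

The space $\cU\times M$ is separable and metrizable. So countably many of the
resulting open sets $\cV_k\times\Int B^k$, where $B^k$ denotes the cube $B_\rho$ of
the $k$th construction, cover all pairs $(f_1,p)$ with $p\in\Lambda_{f_1}$
nonperiodic. Let $g$ belong to the residual subset
$\cU\setminus\bigcup_k(\cV_k\setminus\cO_k)$ of $\cU$. Then every nonperiodic point
of $\Gamma_g$ is interior to its accessibility class.

The same holds for a periodic point $x\in\Gamma_g$. Indeed, construct $\varphi^u$
at $x$ as in \S\ref{ss.flows}. For small $t\neq0$ the point $y=\varphi^u_t(x)$ is
not periodic, since its backward orbit is asymptotic to that of $x$. The map
$\varphi^u_{-t}$ is continuous and injective on a neighborhood of $y$ in $M$
contained in its class. By invariance of domain, the image is a neighborhood of
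$x$.

So all the classes in the closed set $\Gamma_g$ are open. As $M$ is connected,
either $\Gamma_g=\emptyset$ or $M$ is a single class. It remains to see that this
conclusion holds on a neighborhood of $g$. We know that the first alternative is
open. In the second, $K=M$, and for some $k$ the cube $B^k$ lies in one class for
every map in the neighborhood $\cO_k$ of $g$. Each $x\in M$ is joined to $\Int B^k$
by a finite chain of local strong manifolds of $g$. By continuity, such a chain
exists for all $(g',x')$ near $(g,x)$. By compactness of $M$, every $g'$ near $g$
is accessible. \qed

\begin{thebibliography}{ACW2}

\bibitem[ABC]{ABC} M.-C. Arnaud, C. Bonatti and S. Crovisier,
\emph{Dynamiques symplectiques g\'en\'eriques},
Ergodic Theory Dynam. Systems \textbf{25} (2005).

\bibitem[A]{A} A. Avila, \emph{On the regularization of conservative maps},
Acta Math. \textbf{205} (2010).

\bibitem[AB]{AB} A. Avila and J. Bochi, \emph{Nonuniform hyperbolicity, global
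dominated splittings and generic properties of volume-preserving diffeomorphisms},
Trans. Amer. Math. Soc. \textbf{364} (2012).

\bibitem[ABW]{ABW} A. Avila, J. Bochi and A. Wilkinson, \emph{Nonuniform center
bunching and the genericity of ergodicity among $C^1$ partially hyperbolic
symplectomorphisms}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 931--979.

\bibitem[ACW1]{ACW1} A. Avila, S. Crovisier and A. Wilkinson,
\emph{Diffeomorphisms with positive metric entropy},
Publ. Math. IH\'ES \textbf{124} (2016), 319--347.

\bibitem[ACW2]{ACW2} A. Avila, S. Crovisier and A. Wilkinson,
\emph{Symplectomorphisms with positive metric entropy},
Proc. Lond. Math. Soc. (2022), doi:10.1112/plms.12437. We refer to the 2019
version, arXiv:1904.01045.

\bibitem[BT]{BT} V. Baladi and M. Tsujii, \emph{Anisotropic H\"older and Sobolev
spaces for hyperbolic diffeomorphisms}, Ann. Inst. Fourier \textbf{57} (2007).

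\bibitem[B1]{B1} J. Bochi, \emph{Genericity of zero Lyapunov exponents},
Ergodic Theory Dynam. Systems \textbf{22} (2002).

\bibitem[B2]{B2} J. Bochi, \emph{$C^1$-generic symplectic diffeomorphisms: partial
hyperbolicity and zero centre Lyapunov exponents},
J. Inst. Math. Jussieu \textbf{9} (2010); arXiv:0801.2960.

\bibitem[Br]{Br} M. Brin, \emph{Topological transitivity of one class of dynamical
systems and flows of frames on manifolds of negative curvature},
Funct. Anal. Appl. \textbf{9} (1975).

\bibitem[DW]{DW} D. Dolgopyat and A. Wilkinson, \emph{Stable accessibility is $C^1$
dense}, Ast\'erisque \textbf{287} (2003), 33--60.

\bibitem[DZ]{DZ} S. Dyatlov and M. Zworski, \emph{Ruelle zeta function at zero for
surfaces}, Invent. Math. \textbf{210} (2017).

\bibitem[FRS]{FRS} F. Faure, N. Roy and J. Sj\"ostrand, \emph{Semi-classical
approach for Anosov diffeomorphisms and Ruelle resonances},
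Open Math. J. \textbf{1} (2008).

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds},
Lecture Notes in Math. \textbf{583}, Springer, 1977.

\bibitem[M]{M} R. Ma\~n\'e, \emph{Oseledec's theorem from the generic viewpoint},
Proceedings of the International Congress of Mathematicians (Warsaw, 1983).

\bibitem[Ro]{Ro} R. C. Robinson, \emph{Generic properties of conservative systems},
Amer. J. Math. \textbf{92} (1970), 562--603.

\bibitem[RRU]{RRU} F. Rodriguez Hertz, M. A. Rodriguez Hertz and R. Ures,
\emph{Accessibility and stable ergodicity for partially hyperbolic diffeomorphisms
with 1D-center bundle}, Invent. Math. \textbf{172} (2008).

\bibitem[RH]{RH} J. Rodriguez Hertz, \emph{A $C^1$-generic dichotomy: zero Lyapunov
exponents or stable ergodicity}, arXiv:2612.45457.

\bibitem[Ru]{Ru} D. Ruelle, \emph{An inequality for the entropy of differentiable
maps}, Bol. Soc. Brasil. Mat. \textbf{9} (1978).

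\bibitem[TL]{TL} D. Tang and Z. Li, \emph{Generic ergodicity of volume-preserving
$C^1$ diffeomorphisms}, arXiv:2612.44215.

\bibitem[Ze]{Ze} E. Zehnder, \emph{Note on smoothing symplectic and
volume-preserving diffeomorphisms}, in Geometry and Topology,
Lecture Notes in Math. \textbf{597}, Springer, 1977.

\bibitem[Zh]{Zh} P. Zhang, \emph{Partially hyperbolic sets with positive measure
and ACIP for partially hyperbolic systems},
Discrete Contin. Dyn. Syst. \textbf{32} (2012); arXiv:1007.0063.

\end{thebibliography}

\end{document}
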